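\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vx}{Vert}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
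\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Log canonical threshold of the discriminant]{The log canonical threshold of the discriminant of projective hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the log canonical threshold of the discriminant of forms of degree $d$ in $n+1$ variables, for all $n\ge1$ and $d\ge2$. It equals $\big(\binom{n+d}{n+1}-n\big)/\big(d(d-1)^n\big)$, it is attained exactly at the cones, and a single divisor computes it. The proof rests on a structure theorem for $\GL_{n+1}$-invariant varieties of forms with rational singularities. As applications, we find the exact order of magnitude of the probability that a form over a local field of characteristic zero has small discriminant, and we show that $1/(n+1)!$ is the optimal lower bound for the thresholds of the discriminants of isolated hypersurface singularities in $n$ variables.
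\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

The discriminant of a homogeneous polynomial is among the oldest objects of algebraic geometry, and its singularities record all the ways in which a smooth hypersurface can degenerate. Its multiplicities have been expressed through invariants of the degenerate hypersurface (e.g.,~\cite{AC93,Dim86,Par91}), and its order of vanishing along arcs has been studied in arithmetic geometry (e.g.,~\cite{Eri16,PS}). Much less is known about the invariants that are read off from a resolution of singularities. The most basic of these is the log canonical threshold, which controls the largest root of the Bernstein--Sato polynomial and the frequency of small values of the discriminant.

Fix integers $n\ge1$ and $d\ge2$, and let $V=V_{n,d}$ be the vector space of complex forms of degree $d$ in $x_0,\dots,x_n$. The discriminant $\Delta$ is the irreducible polynomial on $V$ whose zero locus $D$ consists of the singular forms. Its log canonical threshold at $F\in V$ is
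\[\lct_F(\Delta)\vcentcolon=\sup\left\{\gamma>0:\ |\Delta|^{-2\gamma}\text{ is integrable near }F\right\}.\]
A form is a \textit{cone} if it involves at most $n$ variables after a linear change of coordinates. We write $\cC\subset D$ for the variety of cones, and we put
\begin{equation}
\label{eq:c}
c_{n,d}\vcentcolon=\frac{\binom{n+d}{n+1}-n}{d(d-1)^n}.
\end{equation}
Our main result identifies this number with the threshold of $\Delta$.

\begin{thm}
\label{thm:main}
For all $n\ge1$ and $d\ge2$, the following hold:
\begin{enumerate}
\item $\lct_F(\Delta)\ge c_{n,d}$ for every $F\in V$, with equality if and only if $F$ is a cone;
\item the pair $(V,c_{n,d}D)$ has exactly one log canonical place, and its center is $\cC$.
\end{enumerate}
In particular, the largest root of the Bernstein--Sato polynomial of $\Delta$ is $-c_{n,d}$.
\end{thm}

For plane cubics, quartics and quintics the threshold is thus $2/3$, $1/2$ and $33/80$, and for cubic and quartic surfaces it is $1/2$ and $8/27$.

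The value of the threshold was known for two infinite families. When $d=2$, the discriminant is the symmetric determinant, whose threshold is $1$. When $n=1$, it is locally a product of discriminants of Weyl groups of type $A$, and the value $c_{1,d}=\frac12+\frac1d$ follows, for instance, from Opdam's formula for the Bernstein--Sato polynomials of such discriminants \cite{Opd89}. In both families the singular forms are classified by discrete data, namely a rank or a partition. No such classification is available in general, since $D$ parametrizes hypersurfaces with arbitrary non-isolated and non-reduced singularities. To our knowledge, the threshold had not been determined for all $d$ for any $n\ge2$.

We avoid a classification by working with the minimal log canonical center. It is invariant under $\GL_{n+1}$, and it has rational singularities by Kawamata's subadjunction \cite{FG12,Kaw98}. This way of using symmetry is familiar from the study of exceptional quotient singularities (e.g.,~\cite{CS11}). What is new here is that these two properties alone almost determine a variety of singular forms.

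\begin{thm}
\label{thm:rat}
Let $W\subset V$ be a closed $\GL_{n+1}$-invariant subvariety with rational singularities. Then a general $F\in W$ can be written, after a linear change of coordinates, as a nonsingular form in $k$ of the variables, for some $0\le k\le n+1$.
\end{thm}

To prove Theorem~\ref{thm:rat}, we start from the classical fact that the Hessian of a form lies in its Jacobian ideal precisely when the form is singular (cf.~\cite{SS75,Vas92}). If $W\subset D$ has rational singularities, we show that the coefficients of such a relation can be chosen to be regular functions on $W$. They then come from a covariant of degree $n$, and there is no nonzero covariant of the required type. Hence the Hessian vanishes identically on $W$. The absence of invariants of small degree was used in a related way by Kumar \cite{Kum13}, who proved that the orbit closures of the determinant and the permanent are not normal; see also \cite{BI17}.

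Our first application concerns the distribution of the values of $\Delta$, which we normalize to have integer coefficients.

\begin{thm}
\label{thm:vol}
Let $K$ be a local field of characteristic $0$ with normalized absolute value $|\cdot|_K$, and let $\mathbf B\subset V(K)$ be the set of forms whose coefficients have absolute value at most $1$. There are constants $C_1,C_2>0$, depending on $K$, $n$ and $d$, such that for $0<\varepsilon\le1$,
\[C_1\,\varepsilon^{c_{n,d}}\le\vol\{F\in\mathbf B:|\Delta(F)|_K\le\varepsilon\}\le C_2\,\varepsilon^{c_{n,d}}.\]
\end{thm}

For example, if $p$ is a fixed prime, the proportion of forms over $\bZ/p^j\bZ$ with vanishing discriminant has exact order $p^{-jc_{n,d}}$.

The second application is local. For an isolated hypersurface singularity $f:(\bC^n,0)\to(\bC,0)$, let $c(f)$ be the log canonical threshold, at the origin, of the reduced discriminant in the base of the semiuniversal deformation of $\{f=0\}$. For a simple singularity with Coxeter number $h$, one has $c(f)=\frac12+\frac1h$ by \cite{Opd89}. We obtain bounds for all singularities.

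\begin{thm}
\label{thm:local}
Let $f\in\bC[x_1,\dots,x_n]$ be a polynomial of degree $d$ with an isolated singularity of multiplicity $m\ge2$ at the origin. Then
\[c_{n,d}\le c(f)\le c_{n,m}.\]
In particular, $c(f)=c_{n,d}$ if $f$ is homogeneous. Every isolated hypersurface singularity in $n$ variables satisfies $c(f)>1/(n+1)!$, and this constant is optimal.
\end{thm}

Section~\ref{sec:pre} gathers the facts about thresholds and forms that we need. Theorem~\ref{thm:rat} is proved in Section~\ref{sec:rat} and Theorem~\ref{thm:main} in Section~\ref{sec:lct}. In Section~\ref{sec:app} we deduce Theorems~\ref{thm:vol} and~\ref{thm:local} and raise a few questions.

\subsection*{Conventions}
Outside \S\ref{subsec:vol}, the ground field is $\bC$. Varieties are reduced and irreducible. We write $G=\GL_{n+1}(\bC)$ and $A=\bC[V]$, and $S_j$ is the space of forms of degree $j$ in $x_0,\dots,x_n$, which is zero for $j<0$. A form is singular if its partial derivatives have a nonzero common zero. Thus a form in one variable is singular only if it is zero, and the zero form in no variables is nonsingular. We abbreviate log canonical to lc and Kawamata log terminal to klt.

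\section{Preliminaries}
\label{sec:pre}

\subsection{Log canonical thresholds and centers}
Our references for this subsection are \cite{DK01,Kol97,KM98}. Let $g\ne0$ be a holomorphic function on a complex manifold. The threshold $\lct_x(g)$ is lower semicontinuous in $x$. It does not increase when $g$ is multiplied by a nonzero holomorphic function, or when $g$ is restricted to a submanifold through $x$ on which it is not identically zero. If $g$ is a nonconstant polynomial, then $\min_x\lct_x(g)$ is rational, and its negative is the largest root of the Bernstein--Sato polynomial of $g$ \cite[\S 10]{Kol97}.

Suppose that $g$ is a regular function on a smooth variety $U$, and write $A_U(E)$ for the log discrepancy of a prime divisor $E$ over $U$. The pair $(U,\gamma\operatorname{div}g)$ is lc (resp.~klt) at $x$ if and only if $\gamma\le\lct_x(g)$ (resp.~$\gamma<\lct_x(g)$). An \textit{lc place} of an lc pair is a divisor $E$ with $A_U(E)=\gamma\ord_Eg$, and its center on $U$ is an \textit{lc center}. On a log resolution, the lc centers are the images of the strata of the union of the lc places appearing there.

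\begin{lem}
\label{lem:center}
Let $\gamma=\min_F\lct_F(\Delta)$. Every lc center of $(V,\gamma D)$ is a $G$-invariant subvariety of $D$. One of them is contained in all the others, and it has rational singularities.
\end{lem}
\begin{proof}
The connected group $G$ preserves $D$ and permutes the finitely many lc centers, so it preserves each of them. In particular, they all contain $0$. An intersection of two lc centers is a union of lc centers \cite[Proposition~1.5]{Kaw97}, so a minimal one is contained in all the others. A minimal lc center of an lc pair on an affine variety has rational singularities by \cite[Theorem~7.2]{FG12}.
\end{proof}

The next lemma contains all that we need about weighted homogeneous functions.

\begin{lem}
\label{lem:weight}
Let $\delta(u,h)\neq0$ be a polynomial on $U=\bC^a\times\bC^b$. Suppose that $w_1,\dots,w_b,\nu$ are positive integers with
\[\delta(u,t^{w_1}h_1,\dots,t^{w_b}h_b)=t^\nu\delta(u,h).\]
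Put $|w|=\sum w_i$ and $\gamma_0=|w|/\nu$, and fix a point $o=(u_0,0)$.
\begin{enumerate}[(i)]
\item We have $\lct_o(\delta)\le\gamma_0$.
\item If $0<\gamma<\gamma_0$ and $(U,\gamma\operatorname{div}\delta)$ is lc near $o$, then no lc center through $o$ is contained in $\{h=0\}$.
\item If $(U,\gamma_0\operatorname{div}\delta)$ is klt at all points near $o$ with $h\ne0$, then $o$ has a neighborhood $\Omega$ such that $\int_\Omega|\delta|^{-2\gamma}=O((\gamma_0-\gamma)^{-1})$ as $\gamma\to\gamma_0^-$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a small $\varepsilon>0$. For $j\ge0$, set
\[\Omega_j=\{\|u-u_0\|\le\varepsilon,\ |h_i|\le(2^{-j}\varepsilon)^{w_i}\text{ for all }i\},\qquad R_j=\Omega_j\setminus\Omega_{j+1}.\]
Rescaling $h$ gives, for every $\gamma$,
\begin{equation}
\label{eq:shell}
\int_{R_j}|\delta|^{-2\gamma}=4^{-j\nu(\gamma_0-\gamma)}\int_{R_0}|\delta|^{-2\gamma}.
\end{equation}
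The closure of $R_0$ is compact and does not meet $\{h=0\}$. Summing \eqref{eq:shell} over $j$ therefore proves (i) and (iii).

For (ii), let $w_{\max}=\max w_i$, and choose $\eta>0$ with $\eta w_{\max}<\nu(\gamma_0-\gamma)$. On $R_j$, the norm $\|h\|$ is at least a fixed positive multiple of $2^{-jw_{\max}}$. By \eqref{eq:shell}, the function $|\delta|^{-2\gamma'}\|h\|^{-2\eta}$ is integrable on $\Omega_0$ for all $\gamma'<\gamma$. The change of variables formula then shows that
\[A_U(E)\ge\gamma\ord_E\delta+\eta\min_i\ord_Eh_i\]
for every divisor $E$ whose center contains $o$. If this center lies in $\{h=0\}$, the last term is positive, so $E$ is not an lc place.
\end{proof}

\subsection{Cones and Hessians}
The discriminant has degree $(n+1)(d-1)^n$ and satisfies (see \cite[Ch.~13]{GKZ94})
\begin{equation}
\label{eq:inv}
\Delta(F\circ g)=\det(g)^{\kappa}\Delta(F)\quad(g\in G),\qquad\text{where }\kappa\vcentcolon=d(d-1)^n.
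\end{equation}
For $F\in V$, let $\Sing(F)\subset\bP^n$ be the set of common zeros of its partial derivatives, and put
\[\Hess(F)=\det(\partial_i\partial_jF),\qquad\Vx(F)=\{q\in\bC^{n+1}:\partial_qF=0\}.\]
The form $F$ is a cone if and only if $\Vx(F)\ne0$. The points of $\bP(\Vx(F))$ are the \textit{vertices} of $F$, and they belong to $\Sing(F)$.

The following fact is classical. We recall its proof, which uses an identity of Gordan and Noether \cite{GN76}.

\begin{lem}
\label{lem:GN}
Suppose that $\Sing(F)$ is finite. If $\Hess(F)=0$, then $F$ is a cone. If $F$ is a cone, then $\Sing(F)$ is a single point, which is a vertex.
\end{lem}
\begin{proof}
If $\Hess(F)=0$, the partial derivatives of $F$ are algebraically dependent. Let $Q$ be a nonzero homogeneous relation of minimal degree among them. Then $\psi=(\nabla Q)(\nabla F)$ is a nonzero polynomial vector field. Differentiating $Q(\nabla F)=0$ shows that the derivation $\sum\psi_i\partial_i$ kills every $\partial_jF$, and hence also every $\psi_j$. Its flow is therefore $x\mapsto x+t\psi(x)$, and
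\[\nabla F(x+t\psi(x))=\nabla F(x).\]
The coefficient of $t^{d-1}$ gives $\nabla F(\psi(x))=0$. As $\Sing(F)$ is finite, $\psi$ takes its values in a single line $\bC q$. Thus $\partial_j\partial_qF=0$ for all $j$, and so $\partial_qF=0$.

If $q$ is a vertex and $p\ne q$ is a singular point, then the line through $p$ and $q$ lies in $\Sing(F)$. This proves the second assertion.
\end{proof}

\subsection{The incidence varieties}
We will use two vector subbundles of the trivial bundle $V\times\bP^n$ over $\bP^n$:
\[\Sigma=\{(F,p):p\in\Sing(F)\},\qquad\Sigma_0=\{(F,p):p\text{ is a vertex of }F\}\subset\Sigma.\]
Their images in $V$ are $D$ and $\cC$. The fiber of $\Sigma_0$ over $p$ is $\Sym^d(p^\perp)$, an irreducible representation of the stabilizer of $p$, and $\Sigma_0\to\cC$ is birational. By Kempf's collapsing theorem (\cite{Kem76}; see also \cite[\S 7.2]{Wey03}), the variety $\cC$ is normal with rational singularities. Hence the natural map
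\begin{equation}
\label{eq:kempf}
\bC[\cC]\longrightarrow\RG(\Sigma_0,\cO_{\Sigma_0})
\end{equation}
is an isomorphism in the derived category $D(A)$ of $A$-modules.

\section{Invariant varieties with rational singularities}
\label{sec:rat}

This section contains the proof of Theorem~\ref{thm:rat}. We isolate the consequence of rational singularities on which it depends, because in \S\ref{subsec:unique} we will need the argument under this weaker hypothesis.

\subsection{Split subvarieties and the Jacobian ideal}

\begin{defn}
\label{def:split}
A closed subvariety $W\subset D$ is \textit{split} if the restriction map $A\to\bC[W]$ factors in $D(A)$ through the natural map $A\to\RG(\Sigma,\cO_\Sigma)$.
\end{defn}

\begin{lem}
\label{lem:split}
A closed subvariety $W\subset D$ with rational singularities is split.
\end{lem}
\begin{proof}
By a theorem of Kov\'acs (\cite{Kov00}; see also \cite[\S 2]{Bha12}), if $W$ has rational singularities and $\pi:Y\to W$ is proper and surjective, then $\cO_W\to R\pi_*\cO_Y$ has a left inverse. Take $Y=\Sigma\times_VW$, and compose this left inverse with $\RG(\Sigma,\cO_\Sigma)\to\RG(Y,\cO_Y)$.
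\end{proof}

Put $e=d-1$ and $\sigma=(n+1)(d-2)$. In the next proposition, $F\in A\otimes S_d$ denotes the universal form, so that $\Hess(F)\in A\otimes S_\sigma$.

\begin{prop}
\label{prop:jac}
If $W$ is split, then there are $b_0,\dots,b_n\in A\otimes S_{\sigma-e}$ such that
\begin{equation}
\label{eq:jac}
\Hess(F)=\sum_{i=0}^nb_i\,\partial_iF\quad\text{in }\bC[W]\otimes S_\sigma.
\end{equation}
\end{prop}
\begin{proof}
Let $\cK$ be the Koszul complex of $\partial_0F,\dots,\partial_nF$ on $V\times\bP^n$. For $0\le j\le n+1$, its term in degree $-j$ is $\cK^{-j}=\wedge^j\bC^{n+1}\otimes\cO(-je)$. Let $\cK'$ be the quotient of $\cK$ by the subcomplex $\cK^0=\cO$. We get an exact triangle
\begin{equation}
\label{eq:tri}
A\longrightarrow\RG(\cK)\longrightarrow\RG(\cK')\xrightarrow{\ \epsilon\ }A[1].
\end{equation}
The map $A\to\RG(\Sigma,\cO_\Sigma)$ factors through $\RG(\cK)$. Since $W$ is split, so does $A\to\bC[W]$. Hence the image $\epsilon_W$ of $\epsilon$ in $\Hom_{D(A)}(\RG(\cK'),\bC[W][1])$ is zero.

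We now compute $\epsilon_W$. The terms of $\cK'$ have cohomology only in degree $n$. Thus $\RG(\cK')$ is represented, functorially, by the complex of finite free $A$-modules
\[H^n(\cK^{-n-1})\longrightarrow H^n(\cK^{-n})\longrightarrow\cdots\longrightarrow H^n(\cK^{-1}),\]
whose first term is in degree $-1$. By Serre duality, the transpose of the first differential is, up to signs,
\[(A\otimes S_{\sigma-e})^{\oplus(n+1)}\longrightarrow A\otimes S_\sigma,\qquad(b_i)\longmapsto\sum b_i\,\partial_iF.\]
It follows that
\begin{equation}
\label{eq:hom}
\Hom_{D(A)}(\RG(\cK'),\bC[W][1])=\frac{\bC[W]\otimes S_\sigma}{\sum_i\partial_iF\cdot(\bC[W]\otimes S_{\sigma-e})}.
\end{equation}

Let $\cK_x$ be the Koszul complex of $x_0,\dots,x_n$, and define $\cK'_x$ in the same way. Euler's formula $\partial_iF=e^{-1}\sum_jx_j\partial_i\partial_jF$ gives a morphism of complexes $\cK\to\cK_x$. It is the identity in degree $0$, and it is multiplication by $e^{-n-1}\Hess(F)$ in degree $-n-1$. The complex $\cK_x$ is exact, so in the analogue of \eqref{eq:tri} the connecting map
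\[\RG(\cK_x')=A\otimes H^n(\bP^n,\cO(-n-1))[1]\longrightarrow A[1]\]
is an isomorphism. By naturality, $\epsilon$ is the composite of this isomorphism with the map $\RG(\cK')\to\RG(\cK'_x)$. Therefore $\epsilon_W$ is a nonzero constant multiple of the class of $\Hess(F)$ in \eqref{eq:hom}, and its vanishing gives \eqref{eq:jac}.
\end{proof}

\subsection{Vanishing of the Hessian}
When $W$ is invariant, the relation \eqref{eq:jac} can be made equivariant, and this forces it to be trivial.

\begin{prop}
\label{prop:hess}
If $W\subset D$ is split and $G$-invariant, then $\Hess(F)=0$ for all $F\in W$.
\end{prop}
\begin{proof}
Regard $b=(b_0,\dots,b_n)$ as a polynomial map $V\times\bC^{n+1}\to\bC^{n+1}$, that is, as a vector field $b(F,x)$ depending on $F$. The map $b\mapsto\sum b_i\partial_iF$ from the space of such vector fields to $\bC[W]\otimes S_\sigma$ is a morphism of rational $G$-modules. The Hessian is semi-invariant, since
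\[\Hess(F\circ g)(x)=\det(g)^2\Hess(F)(gx).\]
By complete reducibility, we can choose $b$ in \eqref{eq:jac} to be semi-invariant with the same character:
\begin{equation}
\label{eq:cov}
b(F\circ g,x)=\det(g)^2\,g^{-1}b(F,gx)\qquad\text{for all }F\in V,\ g\in G.
\end{equation}
It is enough to show that \eqref{eq:cov} implies $b=0$.

First take $g=t\cdot\mathrm{Id}$. Since $2(n+1)-1+\sigma-e=nd$, we get $b(t^dF,x)=t^{nd}b(F,x)$. Thus $b$ is homogeneous of degree $n$ in $F$.

Next suppose that $F$ does not involve $x_0$, and take $g=\operatorname{diag}(t,1,\dots,1)$. Then $b(F,x)=t^2g^{-1}b(F,gx)$, and the right-hand side tends to $0$ with $t$. By \eqref{eq:cov} again, $b(F,\cdot)=0$ for every cone $F$.

Finally, for any linear forms $\ell_1,\dots,\ell_n$ and scalars $t_1,\dots,t_n$, the form $\sum t_i\ell_i^d$ is a cone. Taking the coefficient of $t_1\cdots t_n$ in $b(\sum t_i\ell_i^d,x)=0$, we see that the symmetric $n$-linear map associated with $b$ vanishes at $(\ell_1^d,\dots,\ell_n^d)$. The $d$-th powers span $V$, so $b=0$.
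\end{proof}

A form with vanishing Hessian need not be a cone \cite{GN76}. To finish the argument, we restrict to a linear subspace on which the singularities become isolated.

\begin{proof}[Proof of Theorem~\ref{thm:rat}]
We may assume that $W\subset D$. For $0\le r\le n$, let $W_r\subset V_{r,d}$ be the image of $W$ under the substitution $x_{r+1}=\dots=x_n=0$. This substitution is the limit of the one-parameter subgroup of $G$ that scales $x_{r+1},\dots,x_n$. Hence $W_r=W\cap V_{r,d}$ is a closed $\GL_{r+1}$-invariant subvariety, and $\bC[W_r]$ is the ring of invariants of this one-parameter subgroup in $\bC[W]$. Rational singularities pass to rings of invariants of reductive groups \cite{Bou87}, so $W_r$ has rational singularities.

Let $r$ be the smallest integer such that all members of $W_r$ are singular. If $r=0$, then $W=\{0\}$ by invariance, and we are done. Suppose that $r\ge1$. By Lemma~\ref{lem:split} and Proposition~\ref{prop:hess}, applied in $r+1$ variables, every member of $W_r$ has vanishing Hessian.

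Let $F\in W$ be general. By the minimality of $r$, the restriction of $F$ to a general $r$-dimensional subspace $\Lambda'\subset\bC^{n+1}$ is nonsingular. Take any $[p]\in\Sing(F)$. Then $p\notin\Lambda'$, and we put $\Lambda=\Lambda'\oplus\bC p$. By invariance, $F|_\Lambda$ is a member of $W_r$ in any coordinates on $\Lambda$. Its singular locus contains $[p]$, and it is finite because it misses the hyperplane $\bP(\Lambda')$. By Lemma~\ref{lem:GN}, the point $[p]$ is a vertex of $F|_\Lambda$, so $\partial_pF$ vanishes on $\Lambda'$. The subspaces $\Lambda'$ cover a dense subset of $\bC^{n+1}$, and hence $\partial_pF=0$.

Thus every singular point of $F$ is a vertex. Equivalently, the form induced by $F$ on $\bC^{n+1}/\Vx(F)$ is nonsingular.
\end{proof}

\begin{cor}
If $F$ is singular and is not a cone, then the closure of its $G$-orbit in $V$ does not have rational singularities.
\end{cor}

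\section{The log canonical threshold}
\label{sec:lct}

We prove Theorem~\ref{thm:main} in two steps. The value of the threshold comes from Theorem~\ref{thm:rat} and a local description of $\Delta$ near a cone. A second application of Proposition~\ref{prop:hess} then rules out lc centers that are not contained in $\cC$. Throughout this section we write $c=c_{n,d}$.

\subsection{The discriminant near a cone}

\begin{lem}
\label{lem:slice}
Let $F\in V$ be a nonsingular form in $k$ of the variables, where $s\vcentcolon=n+1-k\ge1$. There is a polynomial map $\Phi:\bC^a\times\bC^b\to V$, \'etale at a point $o=(u_0,0)$ with $\Phi(o)=F$, such that
\begin{enumerate}[(i)]
\item the polynomial $\delta=\Delta\circ\Phi$ is as in Lemma~\ref{lem:weight}, with $\gamma_0=c+(s-1)/\kappa$;
\item near $o$, the preimage of $\{F'\in V:\dim\Vx(F')\ge s\}$ is $\{h=0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Call the variables $y_1,\dots,y_k,z_1,\dots,z_s$, with $F=F(y)$. Write $V=\bigoplus_jV^j$, where $V^j$ consists of the forms of degree $j$ in $z$. The $sk$ forms $z_i\,\partial F/\partial y_j$ are linearly independent in $V^1$. Let $N$ be the direct sum of $\bigoplus_{j\ge2}V^j$ and a complement of their span in $V^1$. Define
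\[\Phi:\big(\Hom(\bC^s,\bC^k)\times V^0\big)\times N\longrightarrow V,\qquad\big((L,f),h\big)\longmapsto(f+h)(y+Lz,z),\]
and let $o=((0,F),0)$. The differential of $\Phi$ at $o$ is bijective by the choice of $N$.

(i) Give $N\cap V^j$ the weight $j$. By \eqref{eq:inv}, we have $\delta=\Delta(f+h)$, and the substitution $z\mapsto tz$ shows that $\delta$ is weighted homogeneous in $h$ of degree $\nu=s\kappa$. By symmetry, the degrees in $z$ of all monomials of degree $d$ add up to
\[\frac{sd}{n+1}\binom{n+d}{n}=s\binom{n+d}{n+1}.\]
Hence $|w|=s\binom{n+d}{n+1}-sk$, and $|w|/\nu=c+(s-1)/\kappa$.

(ii) The forms $f(y+Lz)$ satisfy $\dim\Vx\ge s$. Conversely, let $F'$ be close to $F$ with $\dim\Vx(F')\ge s$. Then $\Vx(F')$ has dimension $s$ and is close to $\Vx(F)=\{y=0\}$, so it equals $\{y+Lz=0\}$ for a small $L$. Thus $F'=\Phi((L,f),0)$ with $f=F'|_{z=0}$ close to $F$. Since $\Phi$ is injective near $o$, the assertion follows.
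\end{proof}

\begin{prop}
\label{prop:value}
We have $\lct_F(\Delta)\ge c$ for all $F\in V$, with equality for $F\in\cC$. Moreover, there is a form $F_0$, equivalent to a nonsingular form in $n$ variables, that lies on every lc center of $(V,cD)$.
\end{prop}
\begin{proof}
The forms equivalent to a nonsingular form in $n$ variables are dense in $\cC$. By Lemma~\ref{lem:slice} with $s=1$, Lemma~\ref{lem:weight}~(i) and semicontinuity, we have $\lct_F(\Delta)\le c$ on $\cC$. In particular, $\gamma\vcentcolon=\min_F\lct_F(\Delta)\le c$.

Let $W$ be the minimal lc center of $(V,\gamma D)$ given by Lemma~\ref{lem:center}, and let $F_0\in W$ be general. By Theorem~\ref{thm:rat}, we may assume that $F_0$ is a nonsingular form in $n+1-s$ variables, and $s\ge1$ because $W\subset D$. By semicontinuity, $\dim\Vx(F)\ge s$ for all $F\in W$. Apply Lemma~\ref{lem:slice} to $F_0$. As $\Phi$ is \'etale at $o$, a component of $\Phi^{-1}(W)$ through $o$ is an lc center of the pulled-back pair near $o$, and it is contained in $\{h=0\}$. Lemma~\ref{lem:weight}~(ii) now gives
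\[\gamma\ge c+\frac{s-1}{\kappa}.\]
Therefore $\gamma=c$ and $s=1$.
\end{proof}

\subsection{Uniqueness of the log canonical place}
\label{subsec:unique}
The form $F_0$ has a single singular point. Finiteness of the singular locus is an open condition, so we obtain:
\begin{equation}
\label{eq:finite}
\text{a general member of any lc center of $(V,cD)$ has finite singular locus.}
\end{equation}
A non-minimal lc center need not have rational singularities. We check Definition~\ref{def:split} directly instead, using the usual tie-breaking perturbation.

\begin{prop}
\label{prop:cones}
Every lc center of $(V,cD)$ is contained in $\cC$.
\end{prop}
\begin{proof}
Let $\rho:X\to V$ be a projective log resolution of $(V,D)$ that is an isomorphism over $V\setminus D$. Write
\begin{equation}
\label{eq:res}
\rho^*D=\sum a_iE_i,\qquad K_X=K_{X/V}=\sum k_iE_i,\qquad B=c\rho^*D-K_X.
\end{equation}
The coefficients of $B$ are at most $1$, and the $E_i$ with coefficient $1$ are the lc places on $X$. Let $T_0$ be the sum of those lc places on $X$ whose image lies in $\cC$. Suppose, for a contradiction, that there are others.

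Choose a $\bQ$-divisor $P=\sum p_iE_i$ such that $-P$ is $\rho$-ample and the ratios $p_i/a_i$ are positive and distinct. Among the lc places on $X$ outside $T_0$, let $T$ be the one for which $p_i/a_i$ is largest, and rescale $P$ so that this ratio is $1$. Then $Z=\rho(T)$ is an lc center not contained in $\cC$. We will show that $Z$ is split. By Lemma~\ref{lem:center}, Proposition~\ref{prop:hess}, \eqref{eq:finite} and Lemma~\ref{lem:GN}, a general member of $Z$ is then a cone, which is the desired contradiction.

Let $I\subset A$ be the ideal of $\cC$, and let $\Theta=T_0|_T$. This is a reduced simple normal crossing divisor on $T$, and the elements of $I$ vanish along it.

\smallskip
\noindent\textit{Step 1: there is a morphism $\theta:\RG(T,\cO_T(-\Theta))\to\bC[Z]$ in $D(A)$ that sends $(\rho^*g)|_T$ to $g|_Z$ for all $g\in I$.}

For a small rational $\eta>0$, put $B'=B+\eta(P-\rho^*D)$. The coefficient of $T$ in $B'$ is $1$, the components of $T_0$ have coefficients less than $2$, and all other coefficients are less than $1$. Hence the divisor
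\[L\vcentcolon=\lceil-B'\rceil=K_X+\lceil-(c-\eta)\rho^*D-\eta P\rceil\]
has coefficient $-1$ along $T$ and satisfies $-T_0-T\le L\le K_X$. By relative Kawamata--Viehweg vanishing, $\RG(X,\cO_X(L))$ is concentrated in degree $0$. It is an ideal of $\RG(X,\cO_X(K_X))=A$ whose elements vanish on $Z$. Consequently, the composite
\[\RG(X,\cO_X(-T_0-T))\longrightarrow\RG(X,\cO_X(-T_0))\longrightarrow\RG(X,\cO_X(K_X))=A\longrightarrow\bC[Z]\]
is zero, because it factors through $\RG(X,\cO_X(L))$. The cone of the first arrow is $\RG(T,\cO_T(-\Theta))$, and we obtain $\theta$.

\smallskip
\noindent\textit{Step 2: if $\cI\subset\cO_\Sigma$ is the ideal of $\Sigma_0$, there is a morphism $\beta:\RG(\Sigma,\cI)\to\bC[Z]$ whose composite with $I\to\RG(\Sigma,\cI)$ is the restriction map.}

By \eqref{eq:finite}, the proper surjection $T\times_V\Sigma\to T$ has finite general fibers. Resolving a component that dominates $T$, we get a smooth variety $Y$ and morphisms $\varphi:Y\to T$ and $\psi:Y\to\Sigma$ over $V$, with $\varphi$ proper, surjective and generically finite. Let $R$ be the divisor of the Jacobian determinant of $\varphi$, so that $K_Y+(\varphi^*\Theta-R)=\varphi^*(K_T+\Theta)$. Let $\Theta'$ be the sum of the prime divisors with positive coefficient in $\varphi^*\Theta-R$.

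A top-degree form with logarithmic poles along $\Theta$ pulls back to a form with at most simple poles. Hence
\begin{equation}
\label{eq:theta}
\varphi^*\Theta-R\le\Theta'.
\end{equation}
Moreover, each component $E$ of $\Theta'$ maps onto a stratum of $\Theta$. Indeed, let $t_1,\dots,t_j$ be local equations of the components of $\Theta$ at a general point of $\varphi(E)$. If $\varphi(E)$ were not a stratum, we could extend them to local coordinates with $t_{j+1}$ vanishing on $\varphi(E)$. Since $dt_{j+1}=t_{j+1}\,d\log t_{j+1}$, a local generator of $\omega_T(\Theta)$ would then have no pole along $E$.

It follows that $E$ maps onto an lc center contained in $\cC$. By \eqref{eq:finite} and Lemma~\ref{lem:GN}, the only singular point of a general member of this center is a vertex. Thus $\psi(E)\subset\Sigma_0$, and sections of $\cI$ pull back to sections of $\cO_Y(-\Theta')$. Using \eqref{eq:theta}, we define $\beta$ as the composite
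\[\RG(\Sigma,\cI)\xrightarrow{\psi^*}\RG(Y,\cO_Y(-\Theta'))\to\RG(Y,\cO_Y(R-\varphi^*\Theta))\xrightarrow{\tau}\RG(T,\cO_T(-\Theta))\xrightarrow{\theta}\bC[Z].\]
Here $\tau$ is obtained from the trace $R\varphi_*\omega_Y\to\omega_T$ by twisting with $\omega_T^{-1}(-\Theta)$ and dividing by $\deg\varphi$. It is a left inverse to pullback, so $\beta$ has the required property by Step~1.

\smallskip
\noindent\textit{Step 3: $Z$ is split.}

The exact sequence $0\to I\to A\to\bC[\cC]\to0$ maps to the triangle obtained by applying $\RG$ to $0\to\cI\to\cO_\Sigma\to\cO_{\Sigma_0}\to0$. The map on third terms is the isomorphism \eqref{eq:kempf}. We therefore have an exact triangle
\[I\longrightarrow A\oplus\RG(\Sigma,\cI)\longrightarrow\RG(\Sigma,\cO_\Sigma)\xrightarrow{+1},\]
in which the first arrow is $g\mapsto(g,-g)$ and the second is the sum of the natural maps. By Step~2, the sum of the restriction map $A\to\bC[Z]$ and $\beta$ vanishes on $I$. Hence it factors through $\RG(\Sigma,\cO_\Sigma)$, and $Z$ is split.
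\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The equality $\lct_F(\Delta)=c$ holds exactly on the union of the lc centers of $(V,cD)$. Thus Propositions~\ref{prop:value} and~\ref{prop:cones} prove (1), and with it the statement on the Bernstein--Sato polynomial.

For (2), we keep the notation of \eqref{eq:res}. By (1) and Lemma~\ref{lem:slice} with $s=1$, Lemma~\ref{lem:weight}~(iii) applies at $F_0$. Hence $F_0$ has a neighborhood $\Omega$ with
\begin{equation}
\label{eq:pole}
\int_\Omega|\Delta|^{-2\gamma}=O\big((c-\gamma)^{-1}\big)\qquad(\gamma\to c^-).
\end{equation}
Suppose that two lc places on $X$ meet. A component of their intersection maps onto an lc center, so it contains a point above $F_0$. Computing in local coordinates at this point, we see that the integral in \eqref{eq:pole} is at least a positive multiple of $(c-\gamma)^{-2}$, a contradiction.

The lc places on $X$ are therefore pairwise disjoint, and each of them meets $\rho^{-1}(F_0)$. Their union is connected near this fiber by the Koll\'ar--Shokurov connectedness theorem \cite[Theorem~5.48]{KM98}, so there is only one. Since $B$ has simple normal crossing support and exactly one coefficient equal to $1$, there is no other lc place over $X$. The center of this place is $\cC$ by (1).
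\end{proof}

\section{Applications to local fields and isolated singularities}
\label{sec:app}

\subsection{Forms with small discriminant}
\label{subsec:vol}
The absolute value $|\cdot|_K$ is normalized so that multiplication by $t$ scales Haar measure on $K$ by $|t|_K$. The upper bound below uses Igusa's method \cite{Igu00}. The absence of a logarithmic factor comes from part (2) of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:vol}]
Write $c=c_{n,d}$, and choose the resolution $\rho$ in \eqref{eq:res} over $\bQ$. The compact set $\rho^{-1}(\mathbf B)\subset X(K)$ is covered by finitely many bounded coordinate boxes in which, up to factors bounded above and below,
\[|\Delta\circ\rho|_K=\prod|t_i|_K^{a_i},\qquad\rho^*(d\vol)=\prod|t_i|_K^{k_i}\,dt.\]
Here we allow $a_i=k_i=0$. By Theorem~\ref{thm:main}, we have $k_i+1\ge ca_i$ for all $i$, with equality for at most one $i$.

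If equality never holds in a box, then $|\Delta\circ\rho|_K^{-c}$ is integrable there, and the box contributes $O(\varepsilon^c)$. Otherwise, say that equality holds for $i=1$. Integrating first over $t_1$, we bound the contribution of the box by a constant times
\[\varepsilon^c\int\prod_{i>1}|t_i|_K^{k_i-ca_i}\,dt_i,\]
and this integral converges. This proves the upper bound.

For the lower bound, take a nonzero rational multiple $F$ of $x_1^d+\dots+x_n^d$ in the interior of $\mathbf B$. The map $\Phi$ of Lemma~\ref{lem:slice} can be chosen over $\bQ$, and it is then a $K$-analytic isomorphism near $o$. For small $t\in K^\times$, consider the points $(u,h)$ with $u$ in a fixed small neighborhood of $u_0$ and $|h_i|_K\le|t|_K^{w_i}$ for all $i$. Their image has volume at least a positive multiple of $|t|_K^{|w|}$, and on it $|\Delta|_K=O(|t|_K^\nu)$. Since $|w|/\nu=c$, the result follows.
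\end{proof}

\subsection{Discriminants of versal deformations}
Let $f$ be as in Theorem~\ref{thm:local}, with Milnor number $\mu$ at the origin. Denote by $\cP_\ell$ the space of polynomials of degree at most $\ell$ in $x_1,\dots,x_n$, and fix $\ell\ge\max\{d,\mu\}$. The local Jacobian ideal of $f$ contains the $\mu$-th power of the maximal ideal, so $\cP_\ell$ surjects onto the Tjurina algebra of $f$. The germ of $\cP_\ell$ at $f$ is therefore the base of a versal deformation of $\{f=0\}$, and it is the product of the semiuniversal base with a smooth germ \cite[Ch.~II, \S 1]{GLS07}.

Fix a small ball around $0\in\bC^n$. Every $g\in\cP_\ell$ close to $f$ has $\mu$ critical points $p_1,\dots,p_\mu$ in this ball, counted with multiplicity. The function
\[\delta(g)\vcentcolon=\prod_{i=1}^\mu g(p_i)\]
is holomorphic, being a norm, and it vanishes exactly on the discriminant. It is a monic polynomial in the constant term of $g$. This polynomial has distinct roots when $g$ is the sum of $f$ and a small general linear form, because such a $g$ has $\mu$ distinct critical values in the ball. Hence both $\delta$ and $\delta|_{\cP_d}$ are reduced. In particular,
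\[c(f)=\lct_f(\delta).\]

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Identify $\cP_d$ with $V$ by homogenization. The germ $\delta|_{\cP_d}$ is reduced and vanishes only on singular forms, so it divides $\Delta$. By Theorem~\ref{thm:main},
\[c(f)=\lct_f(\delta)\ge\lct_f(\delta|_{\cP_d})\ge\lct_f(\Delta)\ge c_{n,d}.\]

For the upper bound, by semicontinuity it suffices to prove $\lct_g(\delta)\le c_{n,m}$ for polynomials $g$ close to $f$ whose lowest homogeneous part $g_m$ is a nonsingular form of degree $m$. Let $N$ be a graded complement of the span of $\partial_1g_m,\dots,\partial_ng_m$ in $\cP_{m-1}$. The map
\[(a,u,h)\longmapsto(u+h)(x+a),\]
where $a\in\bC^n$, $h\in N$, and $u\in\cP_\ell$ has no terms of degree less than $m$, gives local coordinates on $\cP_\ell$ at $g$. Give the part of $N$ of degree $j$ the weight $m-j$. As in Lemma~\ref{lem:slice}, these weights $w_i$ add up to $|w|=\binom{n+m}{n+1}-n$.

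Let $(a,u)$ range over a fixed small neighborhood of $(0,g)$, and suppose that $|h_i|\le t^{w_i}$ for a small $t>0$. Then
\[t^{-m}(u+h)(tx)=u_m(x)+\tilde h(x)+O(t)\]
uniformly on bounded sets, where $\tilde h$ has degree less than $m$ and bounded coefficients. On a sphere of large fixed radius, the gradient of $u_m$ dominates that of the other terms. By Rouch\'e's theorem, the left-hand side has $(m-1)^n$ critical points inside this sphere, counted with multiplicity, and its values there are bounded. Thus $(m-1)^n$ of the factors of $\delta$ are $O(t^m)$, and the others are bounded. We conclude that $\delta=O(t^{m(m-1)^n})$ on a set whose volume is at least a positive multiple of $t^{2|w|}$. Hence
\[\lct_g(\delta)\le\frac{|w|}{m(m-1)^n}=c_{n,m}.\]

Every isolated hypersurface singularity is defined by a polynomial, by finite determinacy. Since $\binom{n+d-1}{n}>n$, we have
\[\binom{n+d}{n+1}-n>\binom{n+d-1}{n+1}\ge\frac{d(d-1)^n}{(n+1)!},\]
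and so $c(f)\ge c_{n,d}>1/(n+1)!$. Finally, $c(x_1^d+\dots+x_n^d)=c_{n,d}$ tends to $1/(n+1)!$ as $d\to\infty$.
\end{proof}

\begin{example}
The discriminant of every reduced plane curve singularity has threshold greater than $1/6$. For $d$ distinct lines through a point, the threshold is
\[c_{2,d}=\frac{d(d+1)(d+2)-12}{6d(d-1)^2}.\]
For $d=3$ this is $2/3$, in agreement with the formula $\frac12+\frac1h$ for $D_4$.
\end{example}

\subsection{Further questions on thresholds}
The forms at which $\Delta$ is most singular are unstable in the sense of geometric invariant theory. On the semistable locus one may hope for the stronger bound $\dim V/\deg\Delta=c_{n,d}+n/\kappa$.

\begin{question}
Is $\lct_F(\Delta)\ge\dim V/\deg\Delta$ for every semistable form $F$?
\end{question}

Next consider the resultant of $n+1$ forms of degree $e$ in $n+1$ variables. At a general system whose first form is zero, Lemma~\ref{lem:weight}~(i) bounds its threshold from above by $\big(\binom{n+e}{n}-n\big)/e^n$. Our argument does not give the opposite inequality, because Lemma~\ref{lem:GN} is specific to systems of partial derivatives.

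\begin{question}
Is the log canonical threshold of this resultant equal to $\min\big\{1,\big(\binom{n+e}{n}-n\big)/e^n\big\}$?
\end{question}

Lastly, our proofs use characteristic $0$ through vanishing theorems and complete reducibility.

\begin{question}
Does Theorem~\ref{thm:vol} remain true over $\mathbb F_q(\!(t)\!)$ when the characteristic is larger than $d$?
\end{question}

\end{document}
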